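\documentclass[leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tate}{\operatorname{Tate}}

\begin{document}

\title[Surfaces not dominated by products of curves]
{Simply connected elliptic surfaces which are not dominated by products of curves}
\author{Claude}
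\date{Autonomous unpublished manuscript}

\begin{abstract}
The known obstructions to dominating a variety by a product of curves come from its fundamental group or from its Hodge structure. We prove that a very general Dolgachev surface of any type other than $(2,3)$, to which neither obstruction applies, is not dominated by a product of curves and has no rational or elliptic multisection.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\renewcommand{\theTheorem}{\Alph{Theorem}}

Grothendieck asked in 1964 whether every variety is dominated by a product of curves, and Serre replied with a counterexample lying in an abelian variety \cite{GS}. Deligne \cite{De} and Schoen \cite{Sch} obtained further examples from the fact that the Hodge structure of a dominated variety is of abelian type, that is, comes from abelian varieties. These arguments leave the following problem: \emph{is every simply connected surface whose Hodge structure is of abelian type dominated by a product of curves?} This covers all simply connected surfaces with $p_g\le 1$. A negative answer is conjectured for a very general K3 surface; see Chen and Gounelas \cite{CG}, who treat isotrivial families of smooth curves. As far as we know, no counterexample of any kind has been found. In this paper, we answer the question in the negative, already for $p_g=0$.

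For coprime integers $m_1,m_2\ge2$, we put
\[
\delta=1-\frac1{m_1}-\frac1{m_2}-\frac1{m_1m_2}
=\frac{(m_1-1)(m_2-1)-2}{m_1m_2}.
\]
This number is positive unless $\{m_1,m_2\}=\{2,3\}$. Our main result is as follows.

\begin{Theorem}\label{thm:main}
Let $m_1,m_2\ge2$ be coprime integers with $\{m_1,m_2\}\ne\{2,3\}$. Let $J\to\PP^1$ be a complex elliptic surface with a section, defined over an algebraically closed subfield $k_0$ of $\CC$. Assume that $J$ has a multiplicative fiber and that its monodromy group maps onto $\SL_2(\ZZ/m_1m_2)$. Let $\pi:Y\to\PP^1$ be a projective elliptic surface with Jacobian $J$ and exactly two multiple fibers, of multiplicities $m_1$ and $m_2$, lying over points $a_1$ and $a_2$ which are algebraically independent over $k_0$. Then the following hold.
\begin{enumerate}
\item If $C$ is a curve and $f:C\to Y$ is a morphism with $\pi\circ f$ non-constant, then
\[
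\delta\cdot\deg(\pi\circ f)\le 2g(C)-2.
\]
\item Let $C$ be a curve, $T$ a variety and $f:C\times T\dasharrow Y$ a rational map. If $\pi\circ f$ is non-constant on $C\times\{s\}$ for general $s\in T$, then $\pi\circ f$ factors through the projection to $C$.
\item $Y$ is not dominated by a product of curves.
\end{enumerate}
\end{Theorem}

The assumptions on $J$ hold whenever $J$ has singular fibers and all of them are of type $I_1$. Hence the theorem has the following consequences.

\begin{Corollary}\label{cor:main}
Let $m_1$ and $m_2$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item A very general Dolgachev surface of type $(m_1,m_2)$ is not dominated by a product of curves. It is simply connected with $p_g=0$.
\item There are projective surfaces homeomorphic to a K3 surface which are not dominated by a product of curves.
\item If $Y$ is as in Theorem~\ref{thm:main}, then every rational map from a connected algebraic group to $Y$ has its image in a fiber of $\pi$. In particular, $Y$ has no rational or elliptic multisection, and two points in different fibers cannot be joined by a chain of images of algebraic groups.
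\end{enumerate}
\end{Corollary}

The surfaces $Y$ are special in the sense of Campana \cite{Ca}, and they are holomorphically dominated by $\CC^2$, by Buzzard and Lu \cite{BL}. Lang's conjectures \cite{La} suggest that entire curves should be accounted for by images of algebraic groups. Part (3) shows that this fails for chain connectedness, even on simply connected surfaces. The closest earlier result on multisections known to us is due to Ulmer \cite{Ul}: a very general elliptic surface with a section and $p_g\ge2$ has no rational curves besides the section and the singular fibers.

The examples need not be transcendental.

\begin{Theorem}\label{thm:Qbar}
Let $m_1$ and $m_2$ be as in Theorem~\ref{thm:main}, and let $J\to\PP^1$ be any elliptic surface over $\overline{\QQ}$ with a section and a multiplicative fiber. Then there is an elliptic surface $Y$ over $\overline{\QQ}$, of type $(m_1,m_2)$ and with Jacobian $J$, such that $Y_{\CC}$ is not dominated by a product of curves and every multisection of $Y_{\CC}$ has geometric genus at least $(m_1-1)(m_2-1)/2$.
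\end{Theorem}

Let us outline the proof. We choose a non-archimedean absolute value for which $a_1$ and $a_2$ are close to a multiplicative fiber. There the Jacobian is a Tate curve, and a torsor under a Tate curve determines a cyclic extension over which alone it can have points. The two multiple fibers force this extension to be branched, and coprimality forces a third branch point which corresponds to no multiple fiber. The outcome is the following statement, made precise in Theorem~\ref{thm:cover}.

\begin{Theorem}\label{thm:intro:cover}
For a suitable absolute value, there is a cyclic covering $Z\to\PP^1$ over the residue field, of degree $n$ and with $2g(Z)-2\ge\delta n$, which has the following property. For every multisection $C$ of $Y$, each component of a reduction of $C$ which dominates $\PP^1$ maps to $\PP^1$ through $Z$.
\end{Theorem}

Hurwitz's formula on these components gives (1) of Theorem~\ref{thm:main}. The finiteness of maps to $Z$ makes certain rational functions on $T$ bounded, hence constant, which gives (2). Part (3) then follows because the fibers of $\pi$ vary in moduli.

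The description of torsors under a Tate curve is classical \cite{Li}. P\'al \cite{Pa} used the Galois action on a degenerate curve to force residue extensions on all of its points. Iwanari and Moriwaki \cite{IM} applied finiteness theorems component by component to semistable varieties of log general type. In our situation the target is not of general type, and the curve $Z$ appears only after degeneration. The method does not decide whether K3 surfaces, Enriques surfaces or Dolgachev surfaces of type $(2,3)$ are dominated by products of curves.

\renewcommand{\thesubsubsection}{\arabic{subsubsection}}
\subsection*{Conventions and terminology}
We collect the notation and the standard results used below.

\subsubsection{}
The ground field $k$ is algebraically closed of characteristic zero. A \emph{curve} is smooth, projective and connected. A variety is \emph{dominated by a product of curves} if it receives a dominant rational map from such a product.

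\subsubsection{}\label{conv:elliptic}
An \emph{elliptic surface} $\pi:Y\to\PP^1$ is smooth, projective and relatively minimal. We write $u$ for the coordinate of $\PP^1$, $J\to\PP^1$ for the Jacobian fibration and $E$ for the generic fiber of $J$. The generic fiber of $\pi$ is a torsor under $E$, and its class $\tau\in H^1(k(u),E)$ has finite order. If the fiber $J_a$ is smooth and $\pi^{-1}(a)$ is not multiple, then $\pi^{-1}(a)$ is smooth. A \emph{multisection} is an irreducible one-dimensional subvariety which dominates $\PP^1$.

\subsubsection{}\label{conv:local}
Let $a\in k$ be a point with $J_a$ smooth, and put $K_a=k(\!(u-a)\!)$. The group $E(K_a)$ is divisible, and its torsion subgroup is that of $J_a(k)$. Thus
\[
H^1(K_a,E)[N]=H^1(K_a,E[N])=\Hom(\Gal(\overline{K}_a/K_a),J_a[N]).
\]
The image of the homomorphism corresponding to $\tau$ is a cyclic subgroup $G_a\subset J_a(k)$. Its order is the multiplicity of $\pi^{-1}(a)$. By the theory of Ogg and Shafarevich, if $J$ has a singular fiber, then any finitely many local classes are induced by a global class which is locally trivial at all other points \cite[Chapter~V, \S4]{CD}.

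\subsubsection{}\label{conv:type}
We say that $Y$ is \emph{of type $(m_1,m_2)$} if $\pi$ has exactly two multiple fibers, their multiplicities $m_1,m_2\ge2$ are coprime, and they lie over points $a_1,a_2\in k$ at which $J$ is smooth. Suppose that $k=\CC$ and that $J$ has a singular fiber. Then $Y$ is simply connected of Kodaira dimension one, and $\chi(\OO_Y)=\chi(\OO_J)$. If $J$ is rational, then $Y$ is called a \emph{Dolgachev surface}. If $J$ is a K3 surface and $m_1m_2$ is odd, then $Y$ is homeomorphic to $J$. If all singular fibers of $J$ are of type $I_1$, then the monodromy group is $\SL_2(\ZZ)$, by the theorem of Moishezon and Livn\'e. We refer to \cite{FM} for these facts.

\subsubsection{}\label{conv:field}
A \emph{non-archimedean field} is a field $k$ as in (1) which is complete for a non-trivial non-archimedean absolute value. Its residue field $\tilde k$ may have positive characteristic. Reduction to $\tilde k$ is denoted by a tilde.

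\subsubsection{}\label{conv:berk}
Let $C$ be a curve over a non-archimedean field, $C^{\an}$ its Berkovich analytification, and $\HH(y)$ the completed residue field at $y\in C^{\an}$. If $y$ is of type~2, the residue field of $\HH(y)$ is the function field of a curve $\widetilde C_y$ over $\tilde k$. Let $\zeta\in(\PP^1)^{\an}$ be the Gauss point. We use the following facts (see \cite[Chapter~4]{Be}, \cite{BPR} and \cite{ABBR}).
\begin{enumerate}
\item[(a)] $C^{\an}$ is arcwise connected, and $\sum_y g(\widetilde C_y)\le g(C)$, where $y$ runs over the points of type~2.
\item[(b)] If $t:C\to\PP^1$ is non-constant, then $t^{-1}(\zeta)$ is a finite non-empty set of points of type~2. Each of them gives a finite map $\tilde t_y:\widetilde C_y\to\PP^1_{\tilde k}$, and $\sum_y\deg\tilde t_y=\deg t$.
\item[(c)] The connected components of $(\PP^1)^{\an}\setminus\{\zeta\}$ are the open residue discs $D(\alpha)$, $\alpha\in\PP^1(\tilde k)$. The branches at $y\in t^{-1}(\zeta)$ correspond to the closed points $P$ of $\widetilde C_y$, and $t$ maps the branch $P$ into $D(\tilde t_y(P))$.
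\end{enumerate}

\renewcommand{\theTheorem}{\arabic{section}.\arabic{Theorem}}

\section{Tate curves around a multiplicative fiber}\label{sec:tate}

Let $k$ be a non-archimedean field with $\operatorname{char}\tilde k\ne2,3$, and let $J\to\PP^1$ be an elliptic surface with a section and a multiplicative fiber at $u=0$. The aim of this section is to describe the torsion points of $E$ near that fiber.

We choose a Weierstrass equation $\eta^2=\xi^3+A\xi+B$ with $A,B\in k[u]$ which is minimal at $0$. Then
\[
\Delta=4A^3+27B^2=u^{\nu}\Delta_1,\qquad \nu\ge1,\qquad A(0)B(0)\Delta_1(0)\ne0,
\]
and $j=6912A^3/\Delta$. For $\varepsilon\in k^{\times}$, put $x=u/\varepsilon$. Let $R=k\langle x\rangle$ be the Tate algebra, and $R^{\circ\circ}$ the set of its elements of Gauss norm less than $1$. We call $\varepsilon$ \emph{small} if
\[
\frac{A}{A(0)},\ \frac{B}{B(0)},\ \frac{\Delta_1}{\Delta_1(0)}\in1+R^{\circ\circ}
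\qquad\text{and}\qquad \frac1j\in R^{\circ\circ}.
\]
This holds once $|\varepsilon|$ is close enough to $0$. If the coefficients of $A$ and $B$ lie in a subfield on which the absolute value is trivial, it holds whenever $|\varepsilon|<1$.

Recall that $R$ is a principal ideal domain with maximal ideals $(x-b)$, $|b|\le1$, and that $R^{\times}=k^{\times}(1+R^{\circ\circ})$. Every unit of $R$ is therefore an $N$-th power if $N$ is invertible in $\tilde k$.

\begin{Proposition}\label{prop:tate}
If $\varepsilon$ is small, there is $q\in x^{\nu}R^{\times}\cap R^{\circ\circ}$ such that $E$ is isomorphic over $R[1/x]$ to the Tate curve $\Tate(q)$.
\end{Proposition}

\begin{proof}
We have $1/j\in x^{\nu}R^{\times}\cap R^{\circ\circ}$. Substituting it into the inverse series $j^{-1}+744j^{-2}+\cdots\in\ZZ[\![j^{-1}]\!]$ of the modular invariant, we obtain $q\in x^{\nu}R^{\times}\cap R^{\circ\circ}$ such that $\Tate(q)$ has invariant $j$. This curve has an equation $\eta^2=\xi^3+A'\xi+B'$ with
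\[
A'=-\tfrac1{48}(1+240q+\cdots),\qquad B'=\tfrac1{864}(1-504q+\cdots).
\]
Thus $A,B,A',B'$ are units of $R$, and the equality of invariants reads $A^3/B^2=A'^3/B'^2$. The unit $\gamma=BA'/(AB')$ satisfies $A=\gamma^2A'$ and $B=\gamma^3B'$. Since $\gamma$ is a square in $R$, the two curves are isomorphic.
\end{proof}

We fix such an isomorphism. For each $N\ge1$, it gives an exact sequence of finite \'etale group schemes over $R[1/x]$,
\[
0\longrightarrow\mu_N\longrightarrow E[N]\overset{\theta}{\longrightarrow}\ZZ/N\longrightarrow0
\]
(see \cite[\S8.8]{KM}). Let $L$ be a complete valued extension of $k$, and $R\to L$ a bounded $k$-algebra homomorphism under which $x\ne0$. By Tate's theorem \cite{Ta}, there is a Galois-equivariant isomorphism $E(\overline L)=\overline L^{\times}/q^{\ZZ}$, which induces $E(L)=L^{\times}/q^{\ZZ}$. It identifies the subgroup $\mu_N$ above with the $N$-th roots of unity.

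In particular, $J_a(k)=k^{\times}/q(a)^{\ZZ}$ for $0<|a|\le|\varepsilon|$. We denote by $\mu(a)\subset J_a(k)$ the image of the group of all roots of unity. The kernel of $\theta$ on $J_a[N]$ is $\mu(a)\cap J_a[N]$.

\begin{Lemma}\label{lem:kill}
Let $L$ be as above. If $\sigma\in H^1(L,E[N])$ maps to zero in $H^1(L,E)$, then $\theta(\sigma)=0$ in $H^1(L,\ZZ/N)$.
\end{Lemma}

\begin{proof}
By the Kummer sequence, $\sigma$ is the coboundary of a point of $E(L)$. Represent this point by $z\in L^{\times}$, and choose $w\in\overline L$ with $w^N=z$. Then $\sigma$ is the class of the cocycle $g\mapsto g(w)/w$. This cocycle takes its values in $\mu_N=\ker\theta$.
\end{proof}

\section{A cyclic covering attached to two multiple fibers}

We keep the notation of \S\ref{sec:tate}. Let $Y$ be an elliptic surface of type $(m_1,m_2)$ with Jacobian $J$. We say that $Y$ is \emph{in Tate position} if the following conditions are satisfied.
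\begin{enumerate}
\item[(T1)] $6m_1m_2$ is invertible in $\tilde k$.
\item[(T2)] $\varepsilon=a_1$ is small, and $|a_1|=|a_2|=|a_1-a_2|$.
\item[(T3)] $G_{a_i}\cap\mu(a_i)=0$ for $i=1,2$.
\end{enumerate}
In this case we use $x=u/\varepsilon$ as the coordinate of the base, so that $\zeta$ is the Gauss point for $x$. We put $b_i=a_i/\varepsilon$. The reductions $\tilde b_1$ and $\tilde b_2$ are distinct and non-zero.

Let $\rho:Z\to\PP^1_{\tilde k}$ be a finite morphism from a curve. A non-constant morphism $t:C\to\PP^1$ is called \emph{$Z$-admissible} if $\tilde t_y$ factors through $\rho$ for every $y\in t^{-1}(\zeta)$.

\begin{Theorem}\label{thm:cover}
Assume that $Y$ is in Tate position. Then there is a cyclic covering $\rho:Z\to\PP^1_{\tilde k}$, of degree $n$, with the following properties.
\begin{enumerate}
\item $m_1m_2$ divides $n$, and $2g(Z)-2\ge\delta n$.
\item For every curve $C$ and every $f:C\to Y$ with $\pi\circ f$ non-constant, $\pi\circ f$ is $Z$-admissible.
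\end{enumerate}
\end{Theorem}

\begin{proof}
Write the order of $\tau$ as $NN'$, where every prime factor of $N$ divides $m_1m_2$ and $N'$ is prime to $m_1m_2$. Then $N'\tau$ has order $N$, and $N$ is invertible in $\tilde k$. Multiplication by $N'$ is bijective on $G_{a_i}$, so $N'\tau$ has the same local groups $G_{a_1}$ and $G_{a_2}$ as $\tau$.

We put
\[
U=\Spec k\Bigl[u,\frac1{\Delta\cdot(u-a_1)(u-a_2)}\Bigr],\qquad
S=R\Bigl[\frac1{x(x-b_1)(x-b_2)}\Bigr].
\]
As $\Delta$ is invertible in $S$, there is a natural morphism $\Spec S\to U$. Over $U$, the surface $J$ is an abelian scheme and $Y$ is a torsor under it. Hence $\tau$ comes from $H^1(U,J_U)$. This group injects into $H^1(k(u),E)$, because $J_U$ is the N\'eron model of $E$. Therefore $N'\tau$ is killed by $N$ in $H^1(U,J_U)$, and it lifts to a class
\[
\sigma\in H^1(U,E[N]).
\]
We pull $\sigma$ back to $\Spec S$ and apply $\theta$. This gives
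\[
\chi=\theta(\sigma)\in H^1(\Spec S,\ZZ/N).
\]

Fix an isomorphism $\ZZ/N\simeq\mu_N$ over $k$. Since $S$ is a principal ideal domain, Kummer theory identifies $H^1(\Spec S,\ZZ/N)$ with $S^{\times}/(S^{\times})^N$. The group $S^{\times}$ is generated by $R^{\times}$, $x$, $x-b_1$ and $x-b_2$, and the elements of $R^{\times}$ are $N$-th powers. Thus $\chi$ is the class of a function
\[
h=x^{e_0}(x-b_1)^{e_1}(x-b_2)^{e_2}\qquad(e_0,e_1,e_2\in\ZZ).
\]

\begin{Claim}\label{claim:order}
For $i=1,2$, the order of $e_i$ in $\ZZ/N$ is $m_i$.
\end{Claim}

Taylor expansion at $a_i$ gives a homomorphism $S\to K_{a_i}$, which maps $R[1/x]$ into $k[\![u-a_i]\!]$. Over $K_{a_i}$, the class $\sigma$ is a homomorphism from the Galois group to $J_{a_i}[N]$ with image $G_{a_i}$ (Conventions and terminology \ref{conv:local}). The class $\chi$ is its composition with $\theta$. By (T3), $\theta$ is injective on $G_{a_i}$, so $\chi$ has order $m_i$ over $K_{a_i}$. On the other hand, the order of $h$ in $K_{a_i}^{\times}/(K_{a_i}^{\times})^N\simeq\ZZ/N$ is the order of $e_i$. This proves the claim.

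\medskip
Let $Z$ be the curve over $\tilde k$ with function field $\tilde k(x,\tilde h^{1/N})$, where
\[
\tilde h=x^{e_0}(x-\tilde b_1)^{e_1}(x-\tilde b_2)^{e_2}.
\]
It is a tame cyclic covering of $\PP^1_{\tilde k}$, unramified outside $\{\tilde b_1,\tilde b_2,0,\infty\}$. Let $n$ be its degree.

\begin{Claim}
$Z$ has property \textup{(1)}.
\end{Claim}

By Claim~\ref{claim:order}, the ramification indices over $\tilde b_1$ and $\tilde b_2$ are $m_1$ and $m_2$. They are coprime, so $m_1m_2$ divides $n$. The indices $n_0$ and $n_\infty$ over $0$ and $\infty$ are the orders of $e_0$ and $e_0+e_1+e_2$ in $\ZZ/N$. Note that $e_1+e_2$ has order $m_1m_2$. Thus, if one of $n_0,n_\infty$ equals $1$, the other equals $m_1m_2$. Otherwise both are at least $2$. In either case,
\[
\Bigl(1-\frac1{n_0}\Bigr)+\Bigl(1-\frac1{n_\infty}\Bigr)\ge1-\frac1{m_1m_2}.
\]
Hurwitz's formula now gives
\[
\frac{2g(Z)-2}{n}\ge-2+\Bigl(1-\frac1{m_1}\Bigr)+\Bigl(1-\frac1{m_2}\Bigr)+\Bigl(1-\frac1{m_1m_2}\Bigr)=\delta.
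\]

\begin{Claim}
$Z$ has property \textup{(2)}.
\end{Claim}

Put $t=\pi\circ f$, let $y\in t^{-1}(\zeta)$, and put $L=\HH(y)$. We have homomorphisms $S\to\HH(\zeta)\to L$. On $k[u]$, their composition agrees with
\[
k[u]\overset{t^*}{\longrightarrow}k(C)\subset L.
\]
The morphism $f$ is a $k(C)$-point of the generic fiber of $\pi$. Hence $\tau$, and therefore $N'\tau$, vanishes in $H^1(L,E)$. By Lemma~\ref{lem:kill}, $\chi$ vanishes over $L$, which means that $h$ is an $N$-th power in $L$. The absolute value of $h$ at $\zeta$ is $1$, so $\tilde h$ is an $N$-th power in the residue field $\tilde k(\widetilde C_y)$ of $L$. Consequently $\tilde k(Z)$ embeds into $\tilde k(\widetilde C_y)$ over $\tilde k(x)$. In other words, $\tilde t_y$ factors through $\rho$.
\end{proof}

\section{Geometric preliminaries on admissible maps}

In this section, $k$ is any non-archimedean field, $C$ is a curve over $k$, and $\rho:Z\to\PP^1_{\tilde k}$ is a finite morphism of degree $n$ with $g(Z)\ge2$. We first bound the degree of a $Z$-admissible map, and then show that such maps cannot move.

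\begin{Proposition}\label{prop:degree}
Let $t:C\to\PP^1$ be $Z$-admissible.
\begin{enumerate}
\item $g(C)\ge g(Z)$.
\item If $\operatorname{char}\tilde k=0$, then $\dfrac{2g(Z)-2}{n}\,\deg t\le2g(C)-2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $y_1,\dots,y_r$ be the points of $t^{-1}(\zeta)$, and put $g_i=g(\widetilde C_{y_i})$. We have $r\ge1$ and $\sum g_i\le g(C)$. Each $\widetilde C_{y_i}$ dominates $Z$, so $g_i\ge g(Z)$. This gives (1).

The map $\widetilde C_{y_i}\to Z$ has degree $(\deg\tilde t_{y_i})/n$. In residue characteristic zero it is separable, so
\[
\frac{2g(Z)-2}{n}\,\deg\tilde t_{y_i}\le2g_i-2.
\]
Summing over $i$, we obtain $(2g(Z)-2)(\deg t)/n\le2g(C)-2r\le 2g(C)-2$.
\end{proof}

\begin{Proposition}\label{prop:rigid}
Let $T$ be a variety over $k$, and let $t\in k(C\times T)$. Assume that, for all closed points $s$ of a dense open subset of $T$, the restriction $t_s$ of $t$ to $C\times\{s\}$ is $Z$-admissible. Then $t\in k(C)$.
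\end{Proposition}

\begin{proof}
We begin with a finiteness lemma.

\begin{Lemma}\label{lem:finite}
Fix $c\in C(k)$ and $d\ge1$. As $t'$ runs over the $Z$-admissible maps $C\to\PP^1$ of degree $d$, the reduction of $t'(c)$ takes only finitely many values in $\PP^1(\tilde k)$.
\end{Lemma}

\begin{proof}
Let $V\subset C^{\an}$ be the set of points $y$ of type~2 with $g(\widetilde C_y)>0$. It is finite by Conventions and terminology \ref{conv:berk}(a). For a $Z$-admissible map $t'$, the set $t'^{-1}(\zeta)$ is a non-empty subset of $V$. So it is enough to treat those $t'$ for which $t'^{-1}(\zeta)$ is a given subset $\Sigma$ of $V$.

Choose an arc $I$ in $C^{\an}$ from $c$ to a point $y\in\Sigma$ such that $I\cap\Sigma=\{y\}$. Let $P\in\widetilde C_y$ be the point corresponding to the branch of $I$ at $y$. These choices do not depend on $t'$. The set $t'(I\setminus\{y\})$ is connected and does not contain $\zeta$. Hence it lies in a single residue disc, which is $D(\tilde t'_y(P))$ by \ref{conv:berk}(c). Thus the reduction of $t'(c)$ is $\tilde t'_y(P)$.

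Finally, $\tilde t'_y=\rho\circ\varphi$ for a non-constant morphism $\varphi:\widetilde C_y\to Z$ of degree at most $d$. By Proposition~\ref{prop:hom}, there are only finitely many such $\varphi$.
\end{proof}

We return to the proposition. After shrinking $T$, we may assume that every $t_s$ is $Z$-admissible of the same degree $d$. Let $W\subset C\times T$ be a dense open set on which $t$ is regular, and let $c$ be a closed point in the image of $W$ in $C$. Then $s\mapsto t(c,s)=t_s(c)$ is a regular function on a dense open subset of $T$.

If this function were not constant, it would take all but finitely many values in $k$. Its values would then have infinitely many different reductions, contrary to Lemma~\ref{lem:finite}. So it is constant for every such $c$, and $t\in k(C)$.
\end{proof}

\section{The case of a non-archimedean ground field}

Combining the last two sections, we obtain the desired properties for every surface in Tate position.

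\begin{Theorem}\label{thm:nonarch}
Let $Y$ be an elliptic surface of type $(m_1,m_2)$ over a non-archimedean field $k$. Assume that $Y$ is in Tate position and that $\{m_1,m_2\}\ne\{2,3\}$.
\begin{enumerate}
\item Let $f:C\to Y$ be a morphism from a curve with $\pi\circ f$ non-constant. Then $2g(C)\ge(m_1-1)(m_2-1)$. If $\operatorname{char}\tilde k=0$, then moreover $\delta\cdot\deg(\pi\circ f)\le2g(C)-2$.
\item Assertion \textup{(2)} of Theorem~\ref{thm:main} holds for $Y$.
\item $Y$ is not dominated by a product of curves.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $Z$ be the curve of Theorem~\ref{thm:cover}. Then
\[
2g(Z)-2\ge\delta n\ge\delta m_1m_2=(m_1-1)(m_2-1)-2>0.
\]

(1) This follows from Theorem~\ref{thm:cover} and Proposition~\ref{prop:degree}.

(2) For $s$ in a dense open subset of $T$, the rational map $f$ restricts to a morphism $f_s:C\to Y$ with $\pi\circ f_s$ non-constant. By Theorem~\ref{thm:cover}, $\pi\circ f_s$ is $Z$-admissible. Thus Proposition~\ref{prop:rigid} applies to $\pi\circ f$.

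(3) Suppose that $f:C_1\times\cdots\times C_r\dasharrow Y$ is dominant, and put $t=\pi\circ f$. The function $t$ depends on at least one of the variables, say the first. Put $T=C_2\times\cdots\times C_r$. By (2), $t$ is a non-constant element of $k(C_1)$.

Hence, for all but finitely many $c\in C_1(k)$, the map $f$ sends $\{c\}\times T$ into the smooth fiber $\pi^{-1}(t(c))$. Since the image of $f$ is two-dimensional, this restriction is non-constant for all but finitely many $c$. For such $c$, the elliptic curve $J_{t(c)}$ is a quotient of the Albanese variety of $T$. By Proposition~\ref{prop:countable}, $j(t(c))$ takes only countably many values. But $j$ has a pole at $u=0$, so $j\circ t$ is a non-constant function on $C_1$. As $k$ is uncountable, this is a contradiction.
\end{proof}

\begin{Remark}
If $\{m_1,m_2\}=\{2,3\}$, then $\delta=0$, and Theorem~\ref{thm:cover} gives only $g(Z)\ge1$. This still excludes rational multisections. Lemma~\ref{lem:finite}, however, is not available, since maps to an elliptic curve can be translated.
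\end{Remark}

\section{The proof of the main theorem}

It remains to put the surfaces of the introduction in Tate position.

\begin{Theorem}\label{thm:position}
Let $Y$ be as in Theorem~\ref{thm:main}. Then there are a non-archimedean field $k$ with $\operatorname{char}\tilde k=0$ and an embedding $\iota:\CC\to k$ such that the base change of $Y$ along $\iota$ is in Tate position.
\end{Theorem}

\begin{proof}
After a change of coordinate defined over $k_0$, we may assume that $J$ has a multiplicative fiber at $u=0$ and that $A,B\in k_0[u]$. The points $a_1,a_2$ remain algebraically independent over $k_0$. In particular, $J$ is smooth over them.

For a non-zero polynomial $F\in k_0[a_1,a_2]$, put $|F|=2^{-\operatorname{ord}F}$, where $\operatorname{ord}$ is the order of vanishing at the origin. This defines a non-archimedean absolute value on $k_0(a_1,a_2)$. It is trivial on $k_0$, and
\[
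|a_1|=|a_2|=|a_1-a_2|=\tfrac12.
\]
Extend it to $\CC$, let $k$ be the completion, and let $\iota_0:\CC\to k$ be the inclusion. The field $k$ is algebraically closed, $\operatorname{char}\tilde k=0$, and $a_1$ is small. Thus (T1) and (T2) hold for every embedding $\iota$ which agrees with $\iota_0$ on $k_0(a_1,a_2)$.

To obtain (T3), let $G'_i\subset J_{a_i}(k)=k^{\times}/q(a_i)^{\ZZ}$ be the subgroup generated by an $m_i$-th root of $q(a_i)$. It is cyclic of order $m_i$, and $G'_i\cap\mu(a_i)=0$.

Let $L_i$ be the algebraic closure of $k_0(a_i)$ in $\CC$. All torsion points of $J_{a_i}$ are defined over $L_i$. Since $a_i$ is transcendental over the algebraically closed field $k_0$, the group $\Gal(L_i/k_0(a_i))$ acts on $J_{a_i}[m_i]$ through the monodromy group modulo $m_i$. By assumption this is $\SL_2(\ZZ/m_i)$, which is transitive on the cyclic subgroups of order $m_i$. So there is $\alpha_i\in\Gal(L_i/k_0(a_i))$ with
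\[
\iota_0(\alpha_i(G_{a_i}))=G'_i.
\]

The fields $L_1$ and $L_2$ are algebraically independent over $k_0$, hence linearly disjoint over it. Therefore $\alpha_1$ and $\alpha_2$ extend to a common automorphism $\alpha$ of $\CC$. Put $\iota=\iota_0\circ\alpha$. As $\alpha$ fixes $k_0(a_1,a_2)$, base change along $\iota$ gives the same $J$, $a_1$ and $a_2$ as base change along $\iota_0$. The local groups of the base change of $Y$ are $\iota(G_{a_i})=G'_i$. Thus (T3) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extension of the ground field preserves genera, degrees and dominance. It also does not affect whether a rational function on $C\times T$ comes from $C$. Hence all three assertions follow from Theorem~\ref{thm:position} and Theorem~\ref{thm:nonarch}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) The Jacobian of a very general Dolgachev surface has twelve fibers of type $I_1$. Moreover, $a_1$ and $a_2$ are algebraically independent over the algebraic closure $k_0$ of the field generated by its Weierstrass coefficients. So Theorem~\ref{thm:main} applies, by Conventions and terminology \ref{conv:type}.

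(2) Let $J$ be an elliptic K3 surface with a section and $24$ fibers of type $I_1$, and let $k_0$ be a countable algebraically closed field of definition. Choose $a_1,a_2$ algebraically independent over $k_0$. By \ref{conv:local}, there is a surface $Y$ of type $(3,5)$ with Jacobian $J$ and multiple fibers over $a_1,a_2$. It is homeomorphic to $J$ by \ref{conv:type}, and Theorem~\ref{thm:main} applies to it.

(3) Let $G$ be a connected algebraic group and $\psi:G\dasharrow Y$ a rational map. Suppose that $\pi\circ\psi$ is not constant. Choose an irreducible one-dimensional subvariety of $G$ through two points $c_1,c_2$ at which $\psi$ is defined and $\pi\circ\psi$ takes different values. Let $C$ be its smooth projective model, and define
\[
f:C\times G\dasharrow Y,\qquad f(c,s)=\psi(sc).
\]
The inequality $\pi(\psi(sc_1))\ne\pi(\psi(sc_2))$ holds for $s$ in a neighborhood of the identity. Hence $\pi\circ f$ is non-constant on a general $C\times\{s\}$. By Theorem~\ref{thm:main}(2), $\pi(\psi(sc))$ does not depend on $s$. This is absurd, because $s\mapsto sc$ is an automorphism of $G$. The remaining statements follow, since rational and elliptic curves are birational to algebraic groups.
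\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Qbar}]
We may assume that the multiplicative fiber lies over $u=0$. Choose a prime $p$ not dividing $6m_1m_2$ and an embedding $\overline{\QQ}\subset\CC_p$. Put $a_1=p^l$ and $a_2=2p^l$, with $l$ so large that $a_1$ is small. Then (T1) and (T2) hold.

Let $G'_i\subset J_{a_i}(\CC_p)$ be generated by an $m_i$-th root of $q(a_i)$. It consists of torsion points, so it is defined over $\overline{\QQ}$. By Conventions and terminology \ref{conv:local}, there is an elliptic surface $Y$ over $\overline{\QQ}$ of type $(m_1,m_2)$, with Jacobian $J$ and with $G_{a_i}=G'_i$. Then $Y_{\CC_p}$ is in Tate position, and Theorem~\ref{thm:nonarch} applies to it. The fields $\CC$ and $\CC_p$ are isomorphic as extensions of $\overline{\QQ}$, so the conclusions hold for $Y_{\CC}$.
\end{proof}

\section*{Appendix}
\renewcommand{\theTheorem}{A.\arabic{Theorem}}
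\setcounter{Theorem}{0}

We include proofs of two standard facts used above. The first is the form of de Franchis' theorem that remains valid for inseparable maps.

\begin{Proposition}\label{prop:hom}
Let $X$ and $Z$ be curves over an algebraically closed field of any characteristic, with $g(Z)\ge2$. For each $d$, there are only finitely many non-constant morphisms $X\to Z$ of degree at most $d$.
\end{Proposition}

\begin{proof}
These morphisms are parametrized by a scheme of finite type. Its tangent space at $\varphi$ is $H^0(X,\varphi^*T_Z)$. This space vanishes, because $\deg\varphi^*T_Z=(2-2g(Z))\deg\varphi<0$. Hence the scheme is finite.
\end{proof}

\begin{Proposition}\label{prop:countable}
An abelian variety over an algebraically closed field of characteristic zero has at most countably many elliptic quotients up to isomorphism.
\end{Proposition}

\begin{proof}
By Poincar\'e's reducibility theorem, every elliptic quotient is isogenous to one of the finitely many simple factors. The curves isogenous to a given elliptic curve are its quotients by finite subgroups, and there are countably many such subgroups.
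\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBR} O. Amini, M. Baker, E. Brugall\'e and J. Rabinoff, Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta, Res. Math. Sci. 2 (2015), Art. 7.

\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, On the structure of non-Archimedean analytic curves, Contemp. Math. 605 (2013), 93--121.

\bibitem{Be} V. Berkovich, Spectral theory and analytic geometry over non-Archimedean fields, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{BL} G. Buzzard and S. Lu, Algebraic surfaces holomorphically dominable by $\CC^2$, Invent. Math. 139 (2000), 617--659.

\bibitem{Ca} F. Campana, Orbifolds, special varieties and classification theory, Ann. Inst. Fourier 54 (2004), 499--630.

\bibitem{CG} X. Chen and F. Gounelas, Isotrivial smooth curves on surfaces, arXiv:2607.19256.

\bibitem{GS} P. Colmez and J.-P. Serre (eds.), Correspondance Grothendieck--Serre, Soc. Math. France, 2001.

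\bibitem{CD} F. Cossec and I. Dolgachev, Enriques surfaces I, Progr. Math. 76, Birkh\"auser, 1989.

\bibitem{De} P. Deligne, La conjecture de Weil pour les surfaces K3, Invent. Math. 15 (1972), 206--226.

\bibitem{FM} R. Friedman and J. Morgan, Smooth four-manifolds and complex surfaces, Ergeb. Math. Grenzgeb. (3) 27, Springer, 1994.

\bibitem{IM} I. Iwanari and A. Moriwaki, Kobayashi-Ochiai's theorem for log schemes, arXiv preprint, 2004.

\bibitem{KM} N. Katz and B. Mazur, Arithmetic moduli of elliptic curves, Ann. of Math. Stud. 108, Princeton Univ. Press, 1985.

\bibitem{La} S. Lang, Hyperbolic and Diophantine analysis, Bull. Amer. Math. Soc. 14 (1986), 159--205.

\bibitem{Li} S. Lichtenbaum, The period-index problem for elliptic curves, Amer. J. Math. 90 (1968), 1209--1223.

\bibitem{Pa} A. P\'al, Solvable points on projective algebraic curves, Canad. J. Math. 56 (2004), 612--637.

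\bibitem{Sch} C. Schoen, Varieties dominated by product varieties, Internat. J. Math. 7 (1996), 541--571.

\bibitem{Ta} J. Tate, A review of non-Archimedean elliptic functions, in: Elliptic curves, modular forms, and Fermat's last theorem, International Press, 1995, 162--184.

\bibitem{Ul} D. Ulmer, Rational curves on elliptic surfaces, J. Algebraic Geom. 26 (2017), 357--377.

\end{thebibliography}

\end{document}
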